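\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\E}{\mathbb E}
\newcommand{\Ent}{\mathrm H}
\newcommand{\En}{\mathcal E}
\newcommand{\avg}[1]{\langle #1\rangle}
\DeclareMathOperator{\artanh}{artanh}

\title{Size of the Largest Induced Forest in Graphs of Given Girth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kelly and Liu proved that, with finitely many exceptions, a 2-connected subcubic graph with $m$ edges and girth at least four or five has a feedback vertex set of size at most $\frac29m$ or $\frac15m$, respectively.
We give the optimal constant and the exceptional graphs for every girth, and then remove the bound on the degrees at both ends of the range.
Every connected triangle-free graph has a feedback vertex set of size at most $\frac3{13}(m+1)$, and every graph of girth $g$ has one of size at most $(\frac16+o(1))m$ as $g\to\infty$.
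Both constants are best possible.
In particular, the largest induced forest in a 4-regular graph of large girth on $n$ vertices has $(\frac23-o(1))n$ vertices.
\end{abstract}

\section{Introduction}
Graphs in this paper are finite and simple, and a graph is {\em subcubic} if its maximum degree is at most three.
We write $n$ and $m$ for the numbers of vertices and edges of the graph $G$ under discussion.
Let $a(G)$ be the largest order of an induced forest in $G$.
The complement of an induced forest is a {\em feedback vertex set}, so the smallest one has size $\phi(G)=n-a(G)$.
We state most results in terms of $\phi$.

Bounds for subcubic graphs go back to Bondy, Hopkins and Staton \cite{BHS}.
Liu and Zhao \cite{LZ} showed that $\phi(G)\le\frac{g}{4g-4}n+\frac{g-3}{2g-2}$ for connected cubic graphs of girth at least $g$, apart from explicit exceptions.
Alon, Mubayi and Thomas \cite{AMT} studied bounds in terms of $m$, and Kelly and Liu found the best such bounds for subcubic graphs of girth four and five.

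\begin{thm}[\cite{KL}]\label{kl}
All but finitely many 2-connected subcubic graphs of girth at least four satisfy $\phi(G)\le\frac29m$, and all but finitely many of girth at least five satisfy $\phi(G)\le\frac15m$.
\end{thm}

Less is known when larger degrees are allowed.
Every triangle-free graph satisfies $\phi(G)\le m/4$ \cite{AMT}, and Shi and Xu proved the following.

\begin{thm}[\cite{SX}]\label{sx}
If $G$ is connected and triangle-free, then $\phi(G)\le\frac1{19}(5m-n+5)$.
\end{thm}

For regular graphs of large girth and degree $4$, $5$ and $6$, Hoppen and Wormald \cite{HW} found induced forests on $0.6045n$, $0.5269n$ and $0.4711n$ vertices; see \cite{HW2} for later work on their method.
For planar graphs of girth at least $g$, Chen, Li and Wang \cite{CLW} recently proved that $\phi(G)\le m/g$.

We first extend Theorem \ref{kl} to every girth.
A graph has {\em type $(k,j)$} if it is 2-connected and subcubic, with exactly $4k-4$ vertices of degree three and $j$ of degree two.
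Such a graph has $6k-6+j$ edges.
Given $g\ge3$, let $k_j$ be the least positive integer $k$ for which some graph of type $(k,j)$ has girth at least $g$, and put
\[
t_g=\max_{j\in\{2,3,4\}}\frac{k_j}{6k_j-5+j}.
\]

\begin{thm}\label{subcubic}
Let $G$ be a 2-connected subcubic graph of girth at least $g\ge3$.
Then $\phi(G)\le t_gm$, unless $G$ has a type $(k,j)$ with $k>t_gm$, in which case $\phi(G)=k$.
For each $g$ there are finitely many exceptions, and infinitely many $G$ satisfy $\phi(G)=t_gm$.
\end{thm}

Finding $k_j$ is a variant of the cage problem.
We will check that
\[
t_3=\tfrac14,\quad t_4=\tfrac29,\quad t_5=\tfrac15,\quad t_6=\tfrac4{21},\quad t_8=\tfrac8{45},\quad t_{12}=\tfrac{32}{189}.
\]
Since $\phi$ is additive over the blocks of a subcubic graph, Theorem \ref{subcubic} also applies without 2-connectivity, with one correction term for each exceptional block and a term $-t_g$ for each cut-edge.

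Theorem \ref{kl} fails if larger degrees are allowed.
Indeed, $r$ disjoint cubes joined in a ring have $13r$ edges and need $3r$ deletions.
For triangle-free graphs, this is the worst ratio.

\begin{thm}\label{trianglefree}
If $G$ is connected and triangle-free, then $\phi(G)\le\frac3{13}(m+1)$.
\end{thm}

Equality holds whenever disjoint cubes are connected by cut-edges.
The bound is smaller than $m/4$ when $m>12$, and smaller than that of Theorem \ref{sx} when $m+1>\frac{13}8n$.

The constants $t_g$ tend to $\frac16$.
Our main theorem says that in this limit no assumption on degrees or connectivity is needed.

\begin{thm}\label{main}
For every $\varepsilon>0$ there exists $g$ such that every graph of girth at least $g$ satisfies $\phi(G)\le(\frac16+\varepsilon)m$.
\end{thm}

Counting edges shows that a $d$-regular graph with $d\ge3$ has $\phi(G)>(m-n)/(d-1)$.
This equals $m/6$ for $d=3$ and for $d=4$, so the constant $\frac16$ is optimal.

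\begin{cor}
For every $\varepsilon>0$, every 4-regular graph of sufficiently large girth satisfies $(\frac23-\varepsilon)n\le a(G)<\frac23n$.
For degrees five and six, $a(G)\ge(\frac7{12}-\varepsilon)n$ and $a(G)\ge(\frac12-\varepsilon)n$, respectively.
\end{cor}

Our proof of Theorem \ref{main} gives no explicit value of $g$.
We also leave open the optimal constant for graphs of unbounded degree and a fixed girth $g\ge5$.

The proofs of Theorems \ref{subcubic} and \ref{trianglefree} use the connection between feedback vertex sets of cubic graphs and maximum genus, due to Huang and Liu \cite{HL} and developed in \cite{LR,NSS}.
Bounds on the maximum genus in terms of girth, for minimum degree at least three, appear in \cite{LL,OWH}.
Through this connection they are the closest precursors of Theorem \ref{subcubic} for general $g$.

For Theorem \ref{main}, every vertex selects a random set of incident edges, and we slowly increase an interaction that encourages each edge to be selected exactly once.
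That such a dynamics should succeed when distant states carry little information is a familiar principle in statistical physics; see \cite{MS}.
We measure progress by a finite version of Bowen's $f$-invariant \cite{Bowen}, and use the decrease of free energy under resampling, as in work of Holley \cite{Holley} and Shriver \cite{Shriver}.

Section \ref{sec:critical} introduces critical graphs, which are used in Sections \ref{sec:subcubic} and \ref{sec:trianglefree} to prove Theorems \ref{subcubic} and \ref{trianglefree}.
The remaining sections are independent of these.
Section \ref{sec:rules} describes the selection rules, Section \ref{sec:deficit} defines the measure of progress, and Section \ref{sec:proof} proves Theorem \ref{main}.

We end with some notation.
The degree of $v$ is $d_v$, its neighborhood is $N(v)$, and $B_r(v)$ and $S_r(v)$ are the sets of vertices at distance at most $r$ and exactly $r$ from $v$.
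The {\em cycle rank} $\beta(G)$ is $m-n$ plus the number of components.
For a subgraph $H$ of $G$, let $\partial(H)=\sum_{v\in V(H)}(\deg_Gv-\deg_Hv)$.

\section{Critical graphs}\label{sec:critical}
A connected graph $G$ with at least one edge is {\em critical} if $\phi(G-e)<\phi(G)$ for every edge $e$.
In any graph $G$, the components $H_1,\dots,H_r$ of a minimal subgraph with the same value of $\phi$ are critical and satisfy $\sum_i\phi(H_i)=\phi(G)$.
We call them {\em pieces} of $G$.

\begin{lemma}\label{critical}
Let $G$ be critical.
\begin{enumerate}
\item Every vertex lies in a minimum feedback vertex set.
\item $G$ is 2-connected.
\item If $\emptyset\ne U\subsetneq V(G)$, then every minimum feedback vertex set of $G[U]$ misses at least two of the edges leaving $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $v$ is an end of $e$, then $\phi(G-v)\le\phi(G-e)<\phi(G)$.
This proves Statement 1.

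Clearly $G\ne K_2$.
Suppose that $G=G_1\cup G_2$, where $G_1$ and $G_2$ both have edges and share only a vertex $v$.
By criticality, both $\phi(G_1)+\phi(G_2-v)$ and $\phi(G_1-v)+\phi(G_2)$ are at most $\phi(G)-1$.
But their sum is at least $\phi(G)+\phi(G-v)=2\phi(G)-1$.
This proves Statement 2.

A set violating Statement 3, together with a minimum feedback vertex set of $G-U$, meets every cycle of $G$.
Then deleting the edges leaving $U$ does not decrease $\phi$, a contradiction.
\end{proof}

We use the following two descriptions of the Betti deficiency.

\begin{thm}[Xuong \cite{Xuong}, Nebesk\'y \cite{Nebesky}]\label{xn}
Let $G$ be connected, and let $\xi$ be the minimum, over spanning trees $T$, of the number of components of $G-E(T)$ with an odd number of edges.
Then $\xi=\max_{A\subseteq E(G)}(c_A+b_A-|A|-1)$, where $G-A$ has $c_A$ components, of which $b_A$ have odd cycle rank.
\end{thm}

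\begin{lemma}\label{type}
A graph of type $(k,j)$ has $\phi\ge k$.
A critical subcubic graph $G$ has type $(\phi(G),j)$ for some $j$.
\end{lemma}

\begin{proof}
Deleting a vertex of degree at most three lowers the cycle rank by at most two, so $\phi\ge\lceil\beta/2\rceil$ for subcubic graphs.
A 2-connected subcubic graph has $2\beta-2$ vertices of degree three, so it has type $(k,j)$ for some $j$ exactly when $\beta=2k-1$.
The first assertion follows.

Let $G$ be critical and subcubic, and let $T$ and $A$ be optimal in Theorem \ref{xn}.
By a theorem of Kotzig (see \cite{NSS}), the edges of a connected graph can be split into adjacent pairs with at most one edge left over.
Hence $(\beta(G)+\xi)/2$ vertices suffice to cover all edges outside $T$.
The components $K$ of $G-A$ satisfy $\beta(G)=\sum_K\beta(K)+|A|-c_A+1$, so
\[
\phi(G)\le\frac{\beta(G)+\xi}2=\sum_K\Big\lceil\frac{\beta(K)}2\Big\rceil\le\phi(G-A).
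\]
By criticality, $A=\emptyset$ and $\phi(G)=\lceil\beta(G)/2\rceil$.
Finally $\beta(G)$ is odd, since $\phi(G)>\phi(G-e)\ge\lceil(\beta(G)-1)/2\rceil$ for any edge $e$.
\end{proof}

\section{Subcubic graphs}\label{sec:subcubic}
We first note that $t_g$ is well defined.
Take a Hamiltonian cubic graph of girth at least $g$ \cite{Sachs}, and either subdivide an edge twice or delete a chord of a Hamilton cycle.
One of the two results has odd cycle rank, so $k_2$ exists.
Further subdivisions show that $k_3$ and $k_4$ exist.
Clearly $t_g>\frac16$.

\begin{proof}[Proof of Theorem \ref{subcubic}]
The ratio $k/(6k-5+j)$ decreases with $k$ when $j\le4$, and is at most $\frac16$ when $j\ge5$.
So every graph $H$ of girth at least $g$ and type $(k,j)$ with $j\ge2$ satisfies $k\le t_g(|E(H)|+1)$.

Suppose that $G$ is not critical, and let $H_1,\dots,H_r$ be pieces of $G$.
Each is a proper subgraph of a 2-connected graph, so $\partial(H_i)\ge2$.
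In particular $H_i$ has at least two vertices of degree two.
By Lemma \ref{type},
\[
\phi(G)=\sum_i\phi(H_i)\le t_g\sum_i\big(|E(H_i)|+\tfrac12\partial(H_i)\big)\le t_gm.
\]
Thus if $\phi(G)>t_gm$, then $G$ is critical and has type $(\phi(G),j)$.
Conversely, if $G$ has type $(k,j)$ with $k>t_gm$, then $\phi(G)\ge k>t_gm$, and so $\phi(G)=k$.
There are finitely many such graphs, because $k\le m/6+1$.

For tightness, let $j$ attain the maximum defining $t_g$.
Arrange $r\ge g$ copies of a graph of type $(k_j,j)$ and girth at least $g$ in a ring, and join consecutive copies by disjoint edges between vertices of degree two.
The result is 2-connected and subcubic, has girth at least $g$, and satisfies $\phi\ge rk_j=t_gm$.
For large $r$ it is not an exception, so equality holds.
\end{proof}

\begin{lemma}
The values of $t_g$ for $g\in\{3,4,5,6,8,12\}$ are as listed after Theorem \ref{subcubic}.
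\end{lemma}

\begin{proof}
We have $1/t_g=6-\max_j(5-j)/k_j$, and the only graph of type $(1,j)$ is the cycle of length $j$.
So for $g=3$ and $g=4$ the maximum is given by the triangle and by $K_{3,3}$ minus an edge, of types $(1,3)$ and $(2,2)$.
A graph of type $(2,2)$ has six vertices, which is too few for girth five, since a ball of radius two about a vertex of degree three would have at least seven.
So for $g=5$ the maximum is given by the Petersen graph minus an edge, of type $(3,2)$.

For $g=6,8,12$, the cubic cages have $N=2\sum_{i<g/2}2^i=14,30,126$ vertices and are 3-connected.
Deleting an edge gives type $(k,2)$ with $k=4,8,32$.
Suppose that a graph of girth at least $g$ has type $(k',j)$ with $2\le j\le4$ and $(5-j)/k'>3/k$.
Then $k'\le k-j+1$, so $g\le n\le N+2-3j$.

We count walks as in \cite{AHL}.
The uniform distribution on directed edges is stationary for the non-backtracking walk, so each step reaches a vertex of degree two with probability $j/m$.
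By Jensen's inequality there are at least $2m\cdot2^{i-ij/m}$ non-backtracking walks with $i+1$ edges.
The walks with at most $g/2$ edges that start along a given edge, in either direction, have distinct last vertices.
Hence $n\ge2\sum_{i<g/2}2^i(1-ij(\ln2)/m)$.
As $2m=3n-j$, this gives
\[
(N-n)(3n-j)<2.8\,j\sum_{i<g/2}i2^i,
\]
where the last sum is $10$, $34$ or $258$.
Whenever $g\le N+2-3j$, this inequality fails at both $n=g$ and $n=N+2-3j$.
Its left side is concave in $n$, so we have a contradiction.
\end{proof}

\section{Triangle-free graphs}\label{sec:trianglefree}
Call a triangle-free critical graph {\em special} if it has type $(2,2)$ or $(3,0)$.
By Mantel's theorem, a triangle-free graph of type $(2,j)$ has $j\ge2$.
The only one with $j=2$ is $K_{3,3}$ minus an edge, since a non-bipartite triangle-free graph on six vertices has at most seven edges.
By considering pieces, we see that a triangle-free subcubic graph with $\phi\ge2$ has at least eight edges.

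\begin{lemma}\label{boundary}
Let $H$ be a critical subgraph of a critical graph $G$ with $V(H)\ne V(G)$.
Then $\partial(H)\ge3$, and $\partial(H)\ge4$ if $H$ is special.
\end{lemma}

\begin{proof}
Assume that $\partial(H)\le3$.
At least two edges leave $V(H)$, so $H$ is induced.
By Statements 1 and 3 of Lemma \ref{critical}, exactly three edges leave $V(H)$, they have distinct ends in $H$, and no minimum feedback vertex set of $H$ contains two of these ends.

If $H$ is $K_{3,3}$ minus an edge, then two of the ends lie on the same side and form a feedback vertex set.
If $H$ is special of type $(3,0)$, then two of the ends are non-adjacent.
Deleting them leaves six edges, so they lie in a feedback vertex set of size three.
Hence $H$ is not special.
\end{proof}

Define $\psi(G)=26\phi(G)-7m+2n$.

\begin{lemma}\label{potential}
Let $G$ be a triangle-free critical graph of maximum degree at most four.
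Then $\psi(G)\le10$ if $G$ is special, and $\psi(G)\le7$ otherwise.
\end{lemma}

\begin{proof}
If $G$ is subcubic, of type $(k,j)$, then $\psi(G)=34-8k-5j$.
The claim follows, as $j\ge4$ when $k=1$ and $j\ge2$ when $k=2$.

We proceed by induction on $n$, and may assume that some vertex $v$ has degree four.
Let $H_1,\dots,H_r$ be pieces of $G-v$, and let $U$ be the set of vertices of $G-v$ in none of them.
Since $\phi(G)=1+\sum_i\phi(H_i)$, counting the ends of the edges outside the pieces gives
\[
\psi(G)=14+\sum_i\big(\psi(H_i)-\tfrac72\partial(H_i)\big)+\sum_{u\in U}\big(2-\tfrac72d_u\big).
\]
By Lemma \ref{boundary} and the induction hypothesis, each term of the two sums is at most $-\frac72$.
So we may assume that there is only one term.
Then $H_1$ spans $G-v$, and $\partial(H_1)$ is even and at least four.
We get $\psi(G)\le7$ unless $H_1$ is special and $H_1=G-v$.

In that case $N(v)$ is an independent set of size four in $H_1$.
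So $H_1$ has type $(3,0)$, and $N(v)$ covers its twelve edges and hence all edges of $G$.
Any three vertices of $N(v)$ then form a feedback vertex set of $G$, contradicting $\phi(G)=4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{trianglefree}]
We use induction on $m$.
If $G$ is not critical, apply the induction hypothesis to its pieces, noting that $\sum_i(|E(H_i)|+1)\le m+1$ by connectivity.
So let $G$ be critical.
If $d_v\ge5$ for some $v$, then $G-v$ is connected and $\phi(G)\le1+\frac3{13}(m-4)<\frac3{13}(m+1)$.
Special graphs have $(\phi,m)=(2,8)$ or $(3,12)$ and satisfy the bound.
In the remaining case $m\le2n$, so Lemma \ref{potential} gives $26\phi(G)\le6m+7$.
By parity, $26\phi(G)\le6m+6$.
\end{proof}

\section{Local rules}\label{sec:rules}
From now on all degrees are between two and five.
We write $\Ent$ for entropy and $I$ for mutual information, with natural logarithms.

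For $2\le d\le5$, let $\nu_d$ be the permutation-invariant distribution of $(s_1,\dots,s_d)\in\{\pm1\}^d$ given by the following table.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|c}
d&\text{number of entries }+1&\text{probabilities}&\rho_d=\E[s_1s_2]\\\hline
2&0,\ 1,\ 2&\frac16,\ \frac23,\ \frac16&-\frac13\\
3&1,\ 3&\frac34,\ \frac14&0\\
4&1,\ 4&\frac23,\ \frac13&\frac13\\
5&1,\ 4,\ 5&\frac7{12},\ \frac16,\ \frac14&\frac25
\end{array}
\]
Each $\nu_d$ has mean zero and a positive definite covariance matrix.
The probability of two or more entries $+1$ is $d/12$.

A {\em state} of a vertex $v$ is a vector $X_v=(s_{vu})_{u\in N(v)}$ in the support of $\nu_v:=\nu_{d_v}$.
We say that $v$ {\em selects} the edge $vu$ if $s_{vu}=1$.
For $0\le\theta<1$ and a vertex set $T$ inducing a tree, put
\[
\mu_T(X_T)=\prod_{v\in T}\nu_v(X_v)\prod_{uv\in E(G[T])}(1-\theta s_{uv}s_{vu}).
\]
Summing over leaves shows that these are probability distributions, consistent under restriction to subtrees.
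To sample $\mu_T$, start at a root $v$ with a state drawn from $\nu_v$.
For each child $u$, let $s_{uv}=-s_{vu}$ with probability $(1+\theta)/2$, draw $X_u$ from $\nu_u$ conditioned on $s_{uv}$, and continue.

We need two properties of these rules.
For $x\in(-1,1)^{d-1}$, let
\[
f_d(x)=\frac{\E_{\nu_d}\big[s_d\prod_{i<d}(1+x_is_i)\big]}{\E_{\nu_d}\big[\prod_{i<d}(1+x_is_i)\big]}.
\]
Then $|f_d|<1$, and $f_d(x)=\rho_d\sum_ix_i+O(|x|^2)$ near zero.

\begin{lemma}\label{lipschitz}
$|f_d(x)|\le(d-1)^{-1/2}\sum_i|x_i|$.
\end{lemma}

\begin{proof}
This is clear for $f_2=-x_1/3$ and $f_3=x_1x_2$.
In terms of the elementary symmetric polynomials $e_i$ of $x$,
\[
f_4=\frac{e_1+2e_2-e_3}{3+e_2+2e_3},\qquad
f_5=\frac{6e_1+5e_2-3e_3+10e_4}{15+6e_2+5e_3-3e_4}.
\]
Let $a$ and $-b$ be the sums of the positive and of the negative entries of $x$, and let $\sigma=a+b$.
Let $w$ be the sum of the positive products $x_ix_j$ with $i<j$.
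Then $e_1=a-b$ and $e_2=w-ab$.
Any three nonzero entries contain a pair with the same sign, and any four contain two such pairs.
So $|e_3|\le\sigma w$ and $|e_4|\le w/2$.

For $d=5$ we may assume that $0<\sigma\le2$.
The bound $|f_5|\le\sigma/2$ says that the following are nonnegative:
\begin{align*}
P_+&=3\sigma+24b+(6\sigma-10)e_2+(5\sigma+6)e_3-(3\sigma+20)e_4,\\
P_-&=27a+3b+(6\sigma+10)(w-ab)+(5\sigma-6)e_3+(20-3\sigma)e_4.
\end{align*}
We have $|e_2|\le\frac38\sigma^2$, $|e_4|\le\sigma^4/256$ and $\sigma|6\sigma-10|\le\frac{25}6$.
Also $e_3\ge-b\sigma^2/3$, since each negative monomial contains a negative entry.
Thus $P_+\ge(3-\frac{25}{16}-\frac{13}{16})\sigma+(24-\frac{64}3)b\ge0$.
Next, $(27a+3b)\sigma\ge48ab$ gives $27a+3b\ge24ab\ge(6\sigma+10)ab$.
Hence $P_-\ge(6\sigma+10)w-6\sigma w-10w=0$.

For $d=4$ we prove that $|f_4|\le\frac47\sigma$, and may assume that $0<\sigma\le\frac74$.
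Now the two expressions are
\begin{align*}
Q_+&=5\sigma+14b-(14-4\sigma)e_2+(8\sigma+7)e_3,\\
Q_-&=19a+5b+(4\sigma+14)(w-ab)+(8\sigma-7)e_3.
\end{align*}
We have $e_2\le\sigma^2/3$, $\sigma(14-4\sigma)\le\frac{49}4$ and
\[
-e_3\le\min\{b\sigma^2/4,\ \sigma^3/27\}\le\min\{0.8b,\ 0.12\sigma\}\le0.6b+0.03\sigma.
\]
Thus $Q_+\ge(5-\frac{49}{12}-0.63)\sigma+(14-12.6)b\ge0$.
Finally, $(19a+5b)\sigma\ge42ab$ gives $19a+5b\ge24ab\ge(4\sigma+14)ab$, so $Q_-\ge14w-7\sigma w\ge0$.
\end{proof}

The second property is that distant states carry little information.
Consider a channel with input $s\in\{\pm1\}$ whose output $Y$ has law $P$ or $Q$ according to $s$.
Its {\em contraction coefficient} is the least $\eta$ such that $I(U;Y)\le\eta I(U;s)$ for every Markov chain $U\to s\to Y$.
It is known \cite{PW} that
\[
1-\eta=\inf_{0<p<1}\sum_y\frac{P(y)Q(y)}{pP(y)+(1-p)Q(y)}.
\]
Consequently
\begin{equation}\label{eta}
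1-\eta\ge\sum_y\min\{P(y),Q(y)\}\qquad\text{and}\qquad1-\eta\ge\Big(\sum_y\sqrt{P(y)Q(y)}\Big)^2.
\end{equation}
In particular, a symmetric channel with output in $\{\pm1\}$ and $\E[sY]=\rho$ has $\eta\le\rho^2$.

We also use the comparison with erasures from \cite{PW}.
Suppose that $Y_1,\dots,Y_k$ are obtained from $s_1,\dots,s_k$ through independent channels with coefficients at most $p$, and that $U\to(s_i)_i\to(Y_i)_i$ is a Markov chain.
Then
\begin{equation}\label{erasure}
I(U;Y_1,\dots,Y_k)\le\E_A\,I(U;(s_i)_{i\in A}),
\end{equation}
where $A$ contains each index independently with probability $p$.
Indeed, $I(U;Y_i\mid W)\le p\,I(U;s_i\mid W)$ when $W$ consists of the other outputs, so the channels can be replaced by erasure channels one at a time.

\begin{lemma}\label{decay}
If $r\ge1$ and $B_r(v)$ induces a tree, then $I(X_v;X_{S_r(v)})\le5\theta^{2r}$ under $\mu_{B_r(v)}$.
\end{lemma}

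\begin{proof}
We claim that under $\nu_d$ the channel from $s_d$ to $(s_1,\dots,s_j)$ has coefficient at most $j/(d-1)$.
This is trivial for $j=0$ and $j=d-1$, and for $j=1$ it follows from $\rho_d^2\le1/(d-1)$.
The other three cases follow from \eqref{eta}.
\begin{itemize}
\item For $(d,j)=(4,2)$, the output $(-1,-1)$ has probability $\frac13$ under both inputs. So $\eta\le\frac23$.
\item For $(d,j)=(5,3)$, the all-minus output has probability $\frac7{30}$ under both inputs, and the all-plus output has probabilities $\frac{17}{30}$ and $\frac2{30}$. So $\eta\le\frac7{10}$.
\item For $(d,j)=(5,2)$, the number of plus signs in the output has laws $\frac1{30}(7,4,19)$ and $\frac1{30}(14,14,2)$. So $\eta\le1-(\frac{22}{30})^2<\frac12$.
\end{itemize}

For an edge $vu$, consider the channel from $s_{vu}$ to the states of those vertices of $S_r(v)$ that are reached through $u$.
We show by induction that its coefficient is at most $\theta^{2r}$.
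The step from $s_{vu}$ to $s_{uv}$ has coefficient at most $\theta^2$, which settles $r=1$.
For $r>1$, apply \eqref{erasure} with $p=\theta^{2r-2}$ to the other $d_u-1$ edges at $u$.
By the claim, the channel starting at $s_{uv}$ has coefficient at most $\E|A|/(d_u-1)=p$.
The composition therefore has coefficient at most $\theta^2p$.
A last application of \eqref{erasure}, with $U=X_v$, proves the lemma.
\end{proof}

\section{The deficit of a process}\label{sec:deficit}
Fix a sequence of graphs $G_1,G_2,\dots$ with degrees between two and five and girth tending to infinity.
We omit the index and write $\lim$ for the limit along a fixed nonprincipal ultrafilter.
In taking this limit, we may assume that all balls of any fixed radius induce trees.
For uniformly bounded numbers $z_v$, put $\avg{z_v}=\lim\frac1n\sum_vz_v$.

Give the vertices independent uniform labels in $[0,1]$.
A family of random variables indexed by vertices $v$, or by ordered pairs $vu$ of adjacent vertices, is {\em local} if each is a function of the labels in $B_r(v)$, with one radius $r$ for the whole sequence.
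The functions may depend on the graph and on the index.
A {\em process} is a local family of states $X=(X_v)$ with $\E X_v=0$ for every $v$.

For $r:V(G)\to\{0,1,\dots\}$, let $T_v=\{a:\operatorname{dist}(a,v)\le r(a)\}$, and define
\begin{align*}
F_r(X)&=\sum_{uv\in E(G)}\Ent(X_{T_u\cup T_v})-\sum_v(d_v-1)\Ent(X_{T_v}),\\
\En_\theta(X)&=-\sum_v\E\log\nu_v(X_v)-\sum_{uv\in E(G)}\E\log(1-\theta s_{uv}s_{vu}).
\end{align*}
We write $F_R$ when $r$ is the constant $R$.
The {\em deficit} of $X$ is
\[
\Delta_\theta(X)=\sup_{R\ge0}\,\lim\frac{\En_\theta(X)-F_R(X)}n,
\]
and $\delta(\theta)$ denotes the infimum of $\Delta_\theta(X)$ over all processes.
We will often use that if $W$ induces a tree, then
\begin{equation}\label{count}
|\{e\in E(G):e\text{ has an end in }W\}|-\sum_{v\in W}(d_v-1)=1.
\end{equation}

\begin{lemma}\label{monotone}
If $r\le r'$ pointwise, then $F_r(X)\ge F_{r'}(X)$.
\end{lemma}

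\begin{proof}
We can pass from $r$ to $r'$ by repeatedly adding a vertex $a$ to a set $T_v$ when $a\in T_u$ for some neighbor $u$ of $v$.
Such a step changes the expression defining $F$ by
\[
\sum_{w\in N(v)\setminus\{u\}}\big(\Ent(X_a\mid X_{T_v\cup T_w})-\Ent(X_a\mid X_{T_v})\big)\le0.\qedhere
\]
\end{proof}

Let $D(T)$ be the relative entropy of the law of $X_T$ with respect to $\mu_T$.
Let $D_{uv}$ be the relative entropy of the law of $(s_{uv},s_{vu})$ with respect to the distribution $(1-\theta ss')/4$ on $\{\pm1\}^2$.

\begin{lemma}\label{control}
For every process $X$ and every $R\ge0$,
\[
\avg{D(\{v\})}+\lim\frac1n\sum_{uv\in E(G)}D_{uv}\le\Delta_\theta(X)
\qquad\text{and}\qquad
\avg{D(B_R(v))}\le6^R\Delta_\theta(X).
\]
Moreover, $\delta(0)=0$ and $0\le\delta(\theta)<\infty$.
\end{lemma}

\begin{proof}
We have
\[
\En_\theta-F_0=\sum_vD(\{v\})+\sum_{uv\in E(G)}\big(I(X_u;X_v)-\E\log(1-\theta s_{uv}s_{vu})\big).
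\]
Since $I(X_u;X_v)\ge I(s_{uv};s_{vu})$ and both signs are uniform, the term of $uv$ is at least $D_{uv}$.
This proves the first inequality.

Put $U_R=\sum_vD(B_R(v))$ and $V_R=\sum_{uv\in E(G)}D(B_R(u)\cup B_R(v))$.
Then
\begin{equation}\label{identity}
\En_\theta-F_R=V_R-\sum_v(d_v-1)D(B_R(v)).
\end{equation}
For $R=0$ this is immediate.
For $R\ge1$, the centers of the balls that contain a given vertex or edge induce a tree, so by \eqref{count} each term of $\En_\theta$ has total coefficient one on the right.

For an edge $uv$, let $A=B_{R+1}(u)$ and $B=B_{R+1}(v)$.
Then $A\cap B=B_R(u)\cup B_R(v)$ and $\mu_{A\cup B}\,\mu_{A\cap B}=\mu_A\mu_B$.
Submodularity of entropy gives $D(A\cup B)\ge D(A)+D(B)-D(A\cap B)$.
Summing over the edges and using \eqref{identity}, we get $\En_\theta-F_{R+1}\ge U_{R+1}-V_R$.
Also $\En_\theta-F_R\ge V_R-4U_R$ by \eqref{identity}.
So $\lim U_{R+1}/n\le2\Delta_\theta(X)+4\lim U_R/n$, and the second inequality follows by induction.

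Independent states with laws $\nu_v$ have $\Delta_0=0$ by \eqref{identity}, and hence have finite deficit for every $\theta$.
\end{proof}

Fix $\theta_0<1$ and let $0\le\theta\le\theta_0$.
The letter $C$ will denote constants that depend only on $\theta_0$.
Given a process $X$, let $h_v=(h_{vu})_{u\in N(v)}$ minimize the function
\[
h\mapsto\E\log\sum_z\nu_v(z)e^{h\cdot z}\prod_{u\in N(v)}(1-\theta z_us_{uv}).
\]
This function differs by at most $C$ from $\log\sum_z\nu_v(z)e^{h\cdot z}$.
The latter tends to infinity with $|h|$, because $\nu_v$ has mean zero and nonsingular covariance.
So $h_v$ exists and $|h_v|\le C$.
Note that $h_v$ is not random.

For $W\subseteq V(G)$, let $K_W$ be the distribution on states $(z_v)_{v\in W}$ proportional to
\[
\prod_{v\in W}\nu_v(z_v)e^{h_v\cdot z_v}\prod_{uv\text{ with an end in }W}(1-\theta z_{uv}z_{vu}),
\]
where $z$ agrees with $X$ outside $W$.
To {\em resample} $W$ is to replace $X_W$ by a sample from $K_W$.
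The vanishing of the gradient at $h_v$ says that resampling $\{v\}$ preserves $\E X_v=0$.

For $J\ge1$ and $W\subseteq B_J(v)$, let $\gamma_J(v,W)$ be the total variation distance between the laws of $X_{B_{J+1}(v)}$ before and after resampling $W$.
Let $\gamma_J(v)$ be its maximum over $W$.

\begin{lemma}\label{gibbs}
For every $J\ge1$ and $\tau>0$, if $\Delta_\theta(X)$ is sufficiently close to $\delta(\theta)$, then $\avg{\gamma_J(v)}\le\tau$.
\end{lemma}

\begin{proof}
Let $\ell=2J+1$, and put
\[
\kappa_a=-\E\log K_{\{a\}}(X_a)-\Ent(X_a\mid X_{B_\ell(a)\setminus\{a\}}).
\]
This is the relative entropy of the law of $X_{B_\ell(a)}$ with respect to its law after resampling $\{a\}$.
In each graph choose a set $A$ of vertices at pairwise distances greater than $\ell$.
Resampling $A$ with fresh labels gives a process $X'$, since one uniform label can be split into two.
Let $Y$ agree with $X$ outside $A$ and be constant on $A$, and let $R\ge\ell$.

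First take $r=R$ on $A$ and $r=R+1$ elsewhere.
Every $T_v$ that contains some $a\in A$ also contains $N(a)$.
So Lemma \ref{monotone} and \eqref{count} give
\[
F_R(X')\ge F_r(X')=F_{R+1}(Y)+\sum_{a\in A}\Ent(X'_a\mid X_{N(a)}).
\]
Next take $r=0$ on $A$ and $r=R+1$ elsewhere.
Then
\begin{align*}
F_{R+1}(X)\le F_r(X)&=F_{R+1}(Y)+\sum_{a\in A}\Big(\sum_{w\in N(a)}\Ent(X_a\mid Y_{T_a\cup T_w})-(d_a-1)\Ent(X_a\mid Y_{T_a})\Big)\\
&\le F_{R+1}(Y)+\sum_{a\in A}\Ent(X_a\mid X_{B_\ell(a)\setminus\{a\}}).
\end{align*}
Finally, since $\E[h_a\cdot X_a]=\E[h_a\cdot X'_a]=0$,
\[
\En_\theta(X)-\En_\theta(X')=\sum_{a\in A}\big(-\E\log K_{\{a\}}(X_a)-\Ent(X'_a\mid X_{N(a)})\big).
\]
Together these give
\[
\En_\theta(X')-F_R(X')\le\En_\theta(X)-F_{R+1}(X)-\sum_{a\in A}\kappa_a.
\]
By Lemma \ref{monotone}, the supremum defining $\Delta_\theta(X')$ may be restricted to $R\ge\ell$.
Hence $\lim\frac1n\sum_{a\in A}\kappa_a\le\Delta_\theta(X)-\delta(\theta)$.
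The vertices can be partitioned into $5^{\ell+1}$ such sets $A$, so $\avg{\kappa_a}\le5^{\ell+1}(\Delta_\theta(X)-\delta(\theta))$.

By Pinsker's inequality, $\gamma_J(v,\{a\})\le\sqrt{\kappa_a}$ for $a\in B_J(v)$.
A law on the states of $B_{J+1}(v)$ that is invariant under resampling each single vertex of $W$ is invariant under resampling $W$.
Indeed, all weights are positive, so once the other states are fixed, the single-vertex updates form an irreducible Markov chain with stationary law $K_W$.
There are finitely many shapes of balls, and each $\gamma_J(v,W)$ is continuous in the law, in $h$ and in $\theta$, which range over compact sets.
Therefore
\[
\gamma_J(v)\le\frac\tau2+C'\sum_{a\in B_J(v)}\sqrt{\kappa_a}
\]
for some $C'=C'(J,\tau,\theta_0)$.
Averaging over $v$ proves the lemma.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}
We keep the setting of Section \ref{sec:deficit}.
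For a bounded family $\xi=(\xi_{vu})$ of random variables indexed by ordered pairs of adjacent vertices, let $\|\xi\|^2=\lim\frac1n\sum_{vu}\E\xi_{vu}^2$.
Given numbers $\lambda_u$ with $|\lambda_u|\le(d_u-1)^{-1/2}$, define
\[
(L\xi)_{vu}=\theta\lambda_u\sum_{w\in N(u)\setminus\{v\}}\xi_{uw}.
\]
Its absolute row and column sums are at most $2\theta$, so $L$ has norm at most $2\theta$.
On centered local families its powers behave much better.
For regular trees this idea appears in \cite{BGHV}.

\begin{lemma}\label{spectral}
If $\xi$ is local and $\E\xi=0$, then $\|L^k\xi\|\le(2k+1)\theta^k\|\xi\|$ for every $k\ge1$.
\end{lemma}

\begin{proof}
Expand each $\xi_{vu}$ in a product orthonormal basis of functions of the labels that contains the constant function.
The constant function does not occur.
Every other basis function depends on the label of some vertex, so its coefficients vanish outside a ball of bounded radius about that vertex.
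By Parseval's identity it suffices to bound the $\ell^2$ operator norm of $L^k$ on a tree.

Root the tree, and call a pair $vu$ {\em downward} if $u$ is a child of $v$, and {\em upward} otherwise.
Downward pairs receive input only from downward pairs, so $L$ is block triangular.
A downward pair $vu$ has at most $d_u-1$ inputs, and each of them feeds no other downward pair.
An upward pair $uw$ feeds at most $d_u-1$ upward pairs, and each of them has no other upward input.
So both diagonal blocks have norm at most $\theta$.
The remaining block has norm at most $2\theta$, and the bound follows.
\end{proof}

The next lemma is the main step.

\begin{lemma}\label{step}
If $0\le\theta\le\theta+t\le\theta_0$, then $\delta(\theta+t)\le(1+Ct)\delta(\theta)+Ct^2$.
\end{lemma}

\begin{proof}
For each $J\ge2$, use Lemma \ref{gibbs} to choose a process $X$ with $\Delta_\theta(X)\le\delta(\theta)+1/J$ and $\avg{\gamma_J(v)}\le1/J$.
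In this proof $o(1)$ refers to $J\to\infty$.
We write $\approx$ and $\lesssim$ for equalities and inequalities that hold up to an additive error family that is bounded by $C$ and has average mean square $o(1)$.

Put $p\oplus p'=(p+p')/(1+pp')$, so that $(1+ps)(1+p's)$ is proportional to $1+(p\oplus p')s$ for $s=\pm1$.
Define local families by $y^0_{vu}=s_{vu}$ and
\begin{equation}\label{recursion}
x^j_{vu}=\tanh h_{vu}\oplus(-\theta y^j_{uv}),\qquad
y^{j+1}_{uv}=\tanh h_{uv}\oplus f_{d_u}\big((x^j_{uw})_{w\in N(u)\setminus\{v\}}\big).
\end{equation}
All $x^j_{vu}$ lie in a compact subinterval of $(-1,1)$ that depends only on $\theta_0$.
Summing over states from the leaves inward shows that, under $K_{B_j(v)}$, the state of $v$ has law proportional to $\nu_v(z)\prod_u(1+x^j_{vu}z_u)$.
Let $M_v(x^j_v)$ be the mean of this law, where $x^j_v=(x^j_{vu})_{u\in N(v)}$.
In the coordinates $\artanh x^j_{vu}$, the map $M_v$ is the gradient of a smooth function with positive definite Hessian.
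So it is bi-Lipschitz on the relevant cube, and $M_v(x)=\Sigma_vx+O(|x|^2)$, where $\Sigma_v$ is the covariance matrix of $\nu_v$.

For $0\le j\le J$, let $Z^j_v=\E[X_v\mid X_{B_{J+1}(v)\setminus B_j(v)}]$.
Then $\E|Z^j_v-M_v(x^j_v)|\le C\gamma_J(v)$, so $Z^j_v\approx M_v(x^j_v)$ uniformly in $j$.
The $Z^j_v$ form a reverse martingale in $j$, and hence $\sum_{j<J}\avg{\E|Z^{j+1}_v-Z^j_v|^2}\le5$.
We can therefore choose $j$ with $J/2\le j<J$ and $x^{j+1}\approx x^j$.
Put $x=x^j$ and $q_v=\E|x_v|^2$, so that $q_v\le5$ and $\|x\|^2=\avg{q_v}$.
We will show that $\avg{q_v}\le C\delta(\theta)+o(1)$.

\medskip\noindent{\bf Claim 1.} {\em $|\E x_v|\lesssim Cq_v$ and $|h_{vu}|\lesssim C(\sqrt{q_u}+\sqrt{q_v})$.}

The first bound follows from $\E M_v(x_v)\approx\E X_v=0$ and the expansion of $M_v$.
For the second, apply $\artanh$ to \eqref{recursion} and use $|\artanh(\theta y)|\le\theta|\artanh y|$.
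This gives
\[
|h_{vu}|\le\theta|h_{uv}|+C\big(|x_u|+|x^{j+1}_{vu}|\big).
\]
Add the same inequality with $u$ and $v$ exchanged, and take expectations.

\medskip\noindent{\bf Claim 2.} {\em $\avg{q_v}\le C_0\avg{q_v^2}+o(1)$, where $C_0$ depends only on $\theta_0$.}

In this claim $|x|$ and $x^2$ are taken entrywise.
Let $L_0$ be the operator $L$ with $\lambda_u=-\rho_{d_u}$.
Taylor expansion of \eqref{recursion} at $h=0$, $x=0$ gives
\[
x\approx c+L_0x+\zeta,\qquad|\zeta_{vu}|\le C\big(h_{vu}^2+h_{uv}^2+|x_u|^2\big),
\]
where $c$ is not random.
By Jensen's inequality, $\avg{q_v^2}\le C\|x^2\|^2$.
So Claim 1 shows that $\|\zeta\|$ and $\|\E x\|$ are at most $C\|x^2\|+o(1)$.
Subtract expectations in the displayed relation, and iterate it $k_0$ times, where $(2k_0+1)\theta_0^{k_0}\le\frac12$.
Lemma \ref{spectral} gives $\|x-\E x\|\le\frac12\|x-\E x\|+C\|\zeta\|+o(1)$.
Hence, for some $C_1=C_1(\theta_0)$,
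\begin{equation}\label{linear}
\|x\|\le C_1\|x^2\|+o(1).
\end{equation}

Now fix $k$ with $(2k+1)\theta_0^k\le1/(2C_1)$, and let $L_1$ be the operator $L$ with $\lambda_u=(d_u-1)^{-1/2}$.
The recursion \eqref{recursion} is Lipschitz in $h$, so Lemma \ref{lipschitz} gives
\[
|x_{vu}|\lesssim(L_1|x|)_{vu}+C(|h_{vu}|+|h_{uv}|).
\]
Since $L_1$ has nonnegative entries, we may iterate this $k$ times.
By Claim 1 and $\E|x_{vu}|\le\sqrt{q_v}$, we obtain
\[
|x|\lesssim L_1^k\big(|x|-\E|x|\big)+w,\qquad\text{where } w_{vu}=C\sum_{a\in B_k(v)}\sqrt{q_a}.
\]
Multiply entrywise by $|x|\le1$.
As $w$ is not random, $\|wx\|^2\le C\avg{q_v\sum_{a\in B_k(v)}q_a}\le C\avg{q_v^2}$.
Lemma \ref{spectral} now yields
\[
\|x^2\|\le\frac1{2C_1}\|x\|+C\avg{q_v^2}^{1/2}+o(1).
\]
Together with \eqref{linear}, this proves Claim 2.

\medskip\noindent{\bf Claim 3.} {\em $\avg{q_v}\le C\delta(\theta)+o(1)$.}

Fix $r\ge1$, and let $J\ge2r$.
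The vector $x^{r-1}_v$ is a function of $X_{S_r(v)}$, so $Z^{r-1}_v\approx\E[X_v\mid X_{S_r(v)}]$.
By the reverse martingale property and Pinsker's inequality,
\[
q_v\lesssim C\,\E|Z^j_v|^2\le C\,\E|Z^{r-1}_v|^2\lesssim C_2\,I(X_v;X_{S_r(v)}),
\]
where $C_2$ depends on $\theta_0$ but not on $r$.
Choose $r$ with $5C_2\theta_0^{2r}\le1/(4C_0)$.
By Lemma \ref{decay}, the right side would be at most $1/(4C_0)$ under $\mu_{B_r(v)}$.
Mutual information is bounded and uniformly continuous in the law on each of the finitely many shapes of $B_r(v)$.
So Pinsker's inequality gives
\[
q_v\lesssim\frac1{2C_0}+C\,D(B_r(v)).
\]
Multiply by $q_v\le5$ and average.
By Lemma \ref{control}, $C_0\avg{q_v^2}\le\frac12\avg{q_v}+C\Delta_\theta(X)+o(1)$.
Claim 3 now follows from Claim 2.

\medskip
Finally, let $uv$ be an edge, and write $y=y^{j+1}_{uv}$ and $y'=y^{j+1}_{vu}$.
Under $K_{B_j(u)\cup B_j(v)}$, the two signs on $uv$ have law proportional to $(1+ys)(1+y's')(1-\theta ss')$.
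Since $B_j(u)\cup B_j(v)\subseteq B_J(v)$, it follows that
\[
\E\frac{s_{uv}s_{vu}}{1-\theta s_{uv}s_{vu}}\approx\E\frac{yy'}{1-\theta yy'}\lesssim C(q_u+q_v).
\]
The last step uses $|y|\le C(|h_{uv}|+|x_u|)$, the corresponding bound for $y'$, and Claim 1.
The left side, summed over the edges, is the derivative of $\En_\theta(X)$ in $\theta$ with $X$ fixed.
The second derivative is at most $Cn$ on $[0,\theta_0]$, and $F_R(X)$ does not involve $\theta$.
By Claim 3,
\[
\delta(\theta+t)\le\Delta_{\theta+t}(X)\le\Delta_\theta(X)+Ct\,\delta(\theta)+Ct^2+o(1).
\]
Letting $J\to\infty$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that the theorem fails for some $\varepsilon\in(0,1)$.
For each $i$, let $G_i$ be a graph of girth at least $i$ with $\phi>(\frac16+\varepsilon)m$ and as few vertices as possible.
Deleting a vertex of degree at most one or at least six would leave a smaller such graph.
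So all degrees are between two and five, and $n\le m\le\frac52n$.

Let $\theta_0=1-\varepsilon$.
Starting from $\delta(0)=0$ and applying Lemma \ref{step} $N$ times with $t=\theta_0/N$, we get $\delta(\theta_0)\le Ce^C/N$.
Hence $\delta(\theta_0)=0$.

Given states on $G_i$, delete every vertex that selects at least two edges, and one end of every edge that is selected by neither end.
Each remaining edge is selected by a remaining vertex, and each remaining vertex selects at most one edge.
So every remaining component has at most one cycle, and at most $n/i$ further deletions leave a forest.

Apply this to processes whose deficits $\Delta_{\theta_0}(X)$ tend to zero.
By Lemma \ref{control} and Pinsker's inequality, up to errors that vanish on average, a vertex $v$ selects at least two edges with probability $d_v/12$, and an edge is selected by neither end with probability $(1-\theta_0)/4$.
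Since $\sum_vd_v/12=m/6$, we conclude that
\[
\lim\frac{\phi(G_i)}n\le\Big(\frac16+\frac\varepsilon4\Big)\lim\frac mn.
\]
This contradicts the choice of the graphs $G_i$.
\end{proof}

\end{document}
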